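\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{Def}[thm]{Definition}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\e{\varepsilon}
\def\g{\mathbf{g}}
\def\dH{\dim_{\mathcal H}}
\def\dP{\dim_{\mathcal P}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\codim}{\operatorname{codim}}

\begin{document}

\title{A sharp form of the Bourgain--He projection theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E\subset\R^d$ be a Borel set of Hausdorff dimension $a\in(0,d)$, and let $\nu$ be a $t$-dimensional Frostman measure on $G(d,k)$ with power decay near Schubert varieties. By theorems of Bourgain and He, $\nu$-almost every projection of $E$ has dimension strictly above $ka/d$. We prove that the sharp bound is $(ka+t)/d$, for all $1\le k<d$ and all $t$ below a threshold depending on $a$ and $d$. This is the exponent conjectured by Li and Liu.

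For larger $t$ their exponent can fail. We find the function that replaces it, and show that it is the sharp bound for every $t$ when $k=1$, when $k=d-1$, and when $E$ has equal Hausdorff and packing dimension.

The proof turns the problem into one about sumsets of scales. It uses no earlier projection, incidence or sum-product theorem, so in the plane it gives a new proof of the projection theorem of Ren and Wang.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Projections in few directions}
Throughout, $1\le k<d$ and $n=d-k$, and $\pi_V$ is the orthogonal projection onto $V\in G(d,k)$. If $E\subset\R^d$ is Borel and $\dH E=a$, then $\dH\pi_VE=\min\{a,k\}$ for almost every $V$ (see \cite{Mat15}). We ask what remains true when $V$ is confined to a set of dimension $t$.

\subsubsection{In the plane}
The examples of Kaufman and Mattila \cite{KM75} show that one cannot hope for more than $\min\{\frac{a+t}2,a,1\}$. Bourgain \cite{Bou10} proved the lower bound $\frac a2+\e$. After work of Orponen and Shmerkin \cite{OS23}, the sharp bound was obtained by Ren and Wang \cite{RW23}.

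\subsubsection{Higher dimensions}
When $d\ge3$ there are linear obstructions: a $k$-plane $U$ has a small projection onto every $V$ in the Schubert variety $\{\det(\pi_V|_U)=0\}$. Examples built from subspaces govern the unrestricted exceptional set problem; see \cite{Gan24}, and \cite{CCL26} for its solution when $k\in\{1,d-1\}$. The standard way to exclude them is condition \eqref{schubert} below.

\begin{Def}
A probability measure $\nu$ on $G(d,k)$ is $t$-admissible, $0<t\le kn$, if $\nu(B(V,\delta))\lesssim\delta^t$ for all $V$ and $\delta>0$, and for some $\kappa>0$
\begin{equation}\label{schubert}
\nu\{V:|\det(\pi_V|_U)|\le\delta\}\lesssim\delta^\kappa,\qquad\forall\,U\in G(d,k),\ \delta>0 .
\end{equation}
\end{Def}

Under \eqref{schubert}, Bourgain \cite{Bou10} for $k=1$ and He \cite{He20} for all $k$ proved that $\dH\pi_VE\ge\frac{ka}d+\e$ for $\nu$-a.e.\ $V$, where $\e=\e(a,d,\kappa)>0$ is small and unspecified. Recently Orponen and Shmerkin \cite{OS26} and Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ26} showed that there is no dimension drop at all if $\nu$ avoids Schubert varieties locally, at every point and scale. That hypothesis excludes the arithmetic examples, and so does not determine $\e$.

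Li and Liu \cite[Theorem 1.3]{LL24} constructed Diophantine examples in which projections to hyperplanes have dimension at most $\frac{(d-1)a+t}d$. In their Conjectures 1.4 and 1.5 (the latter suggested by a referee) they propose the lower bound
\begin{equation}\label{LL}
\frac{ka+t}{d},
\end{equation}
subject to the trivial upper bounds, for some $V$ in any $t$-dimensional family that is not contained in a great circle, respectively in a proper algebraic subset.

\subsection{The sharp bound}
Our first result is that \eqref{LL} is correct in every dimension and codimension, when non-degeneracy is understood as \eqref{schubert} and $t$ is not too large.

\begin{thm}\label{thm-main}
For every $a\in(0,d)$ there is $t_0=t_0(a,d)>0$ with the following property. If $t\le t_0$, $\nu$ is $t$-admissible, and $E\subset\R^d$ is Borel with $\dH E=a$, then
$$\dH\pi_VE\ge\frac{ka+t}{d}\quad\text{for $\nu$-a.e. }V .$$
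\end{thm}

Thus the gain in the Bourgain--He theorem is at least $\min\{t,t_0\}/d$, however small $\kappa$ is. For general $t$ define
\begin{equation}\label{Phi}
\Phi(a,t):=\min\Big\{a,\ k,\ \min_{1\le i\le k,\ 1\le j\le n}\frac{ia+jk-\min\{ij,\,kn-t\}}{i+j}\Big\}.
\end{equation}
Equivalently, a number $u<\min\{a,k\}$ satisfies $u\ge\Phi(a,t)$ if and only if
\begin{equation}\label{region}
j(k-u)+i(a-u)\le\min\{ij,\,kn-t\}\quad\text{for some } 1\le i\le k,\ 1\le j\le n .
\end{equation}
The pair $(k,n)$ gives \eqref{LL}. Comparing it with $(k-1,n)$ and $(k,n-1)$, one checks that $\Phi(a,t)=\frac{ka+t}d$ whenever $t\le\frac{\min\{ka,\,n(d-a)\}}{d-1}$.

\begin{thm}\label{thm-all-t}
Let $\nu$ be $t$-admissible and let $E\subset\R^d$ be Borel with $\dH E=a\in(0,d)$. Suppose that
\begin{enumerate}[(i)]
\item $k=1$ or $k=d-1$; or
\item $E$ has packing dimension $\dP E=a$.
\end{enumerate}
Then $\dH\pi_VE\ge\Phi(a,t)$ for $\nu$-a.e.\ $V$.
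\end{thm}

For $d=2$ condition \eqref{schubert} is automatic, and (i) is the projection theorem of \cite{RW23}. For $d=3$ it covers all cases, and $\Phi(a,t)$ equals
$$\min\Big\{a,1,\frac{a+t}3,\frac{a+(t-1)_+}2\Big\}\ \ (k=1),\qquad
\min\Big\{a,2,\frac{2a+t}3,\frac{a+\max\{1,t\}}2\Big\}\ \ (k=2).$$

\subsection{Sharpness}
Neither theorem can be improved.

\begin{thm}\label{thm-example}
Let $a\in(0,d)$, $t\in(0,kn]$ and $\e>0$. There are a compact set $E$ with $\dH E=\dP E=a$ and a $t$-admissible measure $\nu$, whose support lies in no proper algebraic subset, such that $\dH\pi_VE\le\Phi(a,t)+\e$ for all $V\in\supp\nu$.
\end{thm}

In particular the conjectures of \cite{LL24} need a restriction on the parameters. For $d=3$, $k=2$, $a=\frac52$, $t=1$ they predict $2$, while $\Phi=\frac74$.

One range is left open. If $2\le k\le d-2$, $\dP E>a$ and $t>t_0$, we do not reach $\Phi(a,t)$, and our $t_0$ is small. We expect the following, which would follow from Proposition \ref{prop-comb}(a) for general $k$.

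\begin{conj}
Theorem \ref{thm-all-t} holds without assuming (i) or (ii).
\end{conj}

\subsection{Sumsets of scales}
Here is the idea of the proof in the plane. Let $R$ be the set of scales at which the fibre through a typical point branches, $P$ the set of scales at which $\nu$ branches, and $S$ the set of scales at which the projection is not uniform. The position along the fibre and the value of the projection share $O(N)$ digits of information, spread over $N^2$ pairs of scales. So at a typical pair they are almost exactly independent. Applying this to two nearby directions makes the projection almost invariant under a translation. The outcome is that $R+P$ essentially misses $S$, and the theorem becomes a statement about Schnirelmann density. In higher dimensions there is one such relation for each entry of a $k\times n$ matrix.

Several ingredients are borrowed. Product structure inside tubes is central in \cite{OS23,OS26}. Deriving invariance from two product structures recalls the high entropy method of Einsiedler and Katok \cite{EK03}. We use local entropy averages as in \cite{HS12}, and subspaces attached to scales as in \cite{Hoc15}. Lemma \ref{lem-slope} is a critical subspace argument in the spirit of \cite{BCCT08}, and Lemma \ref{lem-Bes} is a continuous relative of the density theorems of Besicovitch and Mann (see \cite[Chapter I]{HR83}). Beyond textbook facts, we quote only Schnirelmann's theorem and Green's removal lemma.

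\subsection*{Notation}
Write $x=(y,z)\in\R^k\times\R^n$, and let $\pi_M(x)=y+Mz$ for $M\in\R^{k\times n}$. On bounded sets the chart $M\mapsto V=(\ker\pi_M)^\perp$ is bi-Lipschitz, and $\pi_M$ differs from $\pi_V$ by a linear isomorphism of bounded distortion. We identify $M$ with $V$. Lebesgue measure on $\R$ is denoted by $|\cdot|$.

\subsection*{Organization}
Section \ref{sec-example} constructs the examples. Section \ref{sec-comb} solves the additive problem on the line. Section \ref{sec-info} establishes the relation between scales. In Section \ref{sec-proof} we combine the two and prove Theorems \ref{thm-main} and \ref{thm-all-t}.

\section{Sharpness examples}\label{sec-example}

We prove Theorem \ref{thm-example}. If $\Phi(a,t)=\min\{a,k\}$, the invariant measure and any compact $E$ of the right dimensions will do. Otherwise let $u=\Phi(a,t)$ and let $(i,j)$ give equality in \eqref{region}. Put
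$$\beta=\frac{a-u}j,\qquad\gamma=\frac{k-u}i,\qquad\theta=1-\beta-\gamma .$$
Then $\beta,\gamma>0$, $\theta\ge0$ and $kn-ij+ij\theta\ge t$. We may assume that $\theta':=\theta+\e/k<1$.

Take a rapidly increasing sequence of integers $h_l$, and set $N_l=l^2h_l$ and $N_0=0$. Let $Z_l(\lambda)$ consist of the first $\lfloor\lambda h_l\rfloor$ integers of each block $(bh_l,(b+1)h_l]$, $b\ge0$. Let $A,R\subset\mathbb N$ agree with $Z_l(1-\gamma)$ and $Z_l(\beta)$ on $(lh_l,(l+1)h_{l+1}]$, and let $P$ agree with $Z_l(\theta')$ on $(N_{l-1},N_l]$. Then $A$ and $R$ have densities $1-\gamma$ and $\beta$. Since $N_{l-1}=o(h_l)$, the set $P$ has lower density at least $\theta'$, and $P\cap[1,N_l]\subset Z_l(\theta')$ for large $l$.

Let $C_A$ be the set of numbers in $[0,1]$ whose binary digits vanish outside $A$, and put
$$E=C_A^{\,i}\times[0,1]^{k-i}\times C_R^{\,j}\times\{0\}^{n-j}.$$
Both dimensions of $E$ equal $k-i\gamma+j\beta=a$. Let $\nu$ be the law of a matrix with independent entries. Those in the upper left $i\times j$ block follow the coin-tossing measure on $C_P$, and the others are uniform in $[0,1]$. The support is a product of infinite sets, so it is Zariski dense.

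The coin-tossing measure is Frostman with some exponent $\theta''>\theta$, so $\nu$ is $t$-Frostman. By the Cauchy--Binet formula, $Q(M)=\det(\pi_M|_U)$ is affine in each entry and has a coefficient of size $\gtrsim1$. Write $Q=Q_0+M_{11}Q_1$. If $|Q|\le\delta$, then either $|Q_0|,|Q_1|\le2\sqrt\delta$, or $M_{11}$ lies in an interval of length $O(\sqrt\delta)$ determined by the other entries. Induction on the number of entries gives \eqref{schubert}.

Now fix $M\in\supp\nu$, and let $N=N_l$ and $b=\lceil(\beta+\theta')h_l\rceil$. Freeze the first $lh_l$ digits of every coordinate of $x\in E$, which can be done in $2^{o(N)}$ ways. Multiplying out block by block, each of the first $i$ coordinates of $\pi_Mx$ is a constant plus
$$\sum_{0\le c<l^2}w_c\,2^{-ch_l-b}+O(l^22^{-N}),\qquad w_c\in\Z,\quad 0\le w_c\lesssim l^22^{b}.$$
It therefore lies in one of $2^{(\beta+\theta'+o(1))N}$ intervals of length $2^{-N}$. Hence $\dH\pi_ME\le k-i+i(\beta+\theta')\le u+\e$. \qed

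\section{Sumsets of scales}\label{sec-comb}

In this section all given sets are finite unions of bounded intervals, and points count as intervals.

\begin{Def}
A $t$-system on $[0,L]$ consists of compact sets $R_1\supset\dots\supset R_n$ and $S_1\supset\dots\supset S_k$ in $[0,L]$, and compact sets $P_{ij}\subset[0,\infty)$ containing $0$, such that
$$(R_j+P_{ij})\cap S_i=\emptyset\quad\forall\,i,j,\qquad\sum_{i,j}|P_{ij}\cap[0,x]|\ge tx\quad\forall\,x\in[0,L].$$
\end{Def}

In particular $R_1\cap S_1=\emptyset$. Restricting the $R_j$ and $S_i$ to a closed subinterval, called a \emph{window}, gives a $t$-system again. Reflecting $[0,L]$ exchanges the two families.

\begin{prop}\label{prop-comb}
Let $e,f>0$, and suppose that a $t$-system satisfies
\begin{equation}\label{loaded}
\sum_j|R_j\cap[0,x]|\ge fx,\qquad\sum_i|S_i\cap[L-x,L]|\ge ex,\qquad\forall\,x\in[0,L].
\end{equation}
\begin{enumerate}[(a)]
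\item If $k=1$ or $n=1$, then $je+if\le\min\{ij,kn-t\}$ for some $1\le i\le k$, $1\le j\le n$.
\item For every $\eta>0$ there is $t_1(\eta,d)>0$ such that if $e,f\ge\eta$ and $t\le t_1$, then $ne+kf\le kn-t$.
\end{enumerate}
\end{prop}

We say that $X$ is \emph{$(\theta,w)$-dense from $r$} if $|X\cap[r,r+x]|\ge\theta x$ for $0\le x\le w$. The mirror image of this notion is \emph{dense towards $s$}. If $X$ is closed and $\theta,w>0$, such a point belongs to $X$.

Suppose $|X\cap J|\ge\theta|J|$ for an interval $J=[r_0,r_1]$, and let $\theta'<\theta$. If $r\in J$ minimizes $|X\cap[r_0,r]|-\theta'r$, then
\begin{equation}\label{sun}
X\text{ is }(\theta',r_1-r)\text{-dense from }r,\qquad|X\cap[r,r_1]|-\theta'(r_1-r)\ge(\theta-\theta')|J| .
\end{equation}
In particular $r_1-r\ge\frac{\theta-\theta'}{1-\theta'}|J|$.

\begin{lem}\label{lem-Bes}
Suppose $0\in P$ and $(R+P)\cap S=\emptyset$. Let $r\in R$, $s\in S$, $r<s$, and let $P$ be $(\theta,s-r)$-dense from $0$. Then $|R\cap[r,s]|+|S\cap[r,s]|\le(1-\theta)(s-r)$.
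\end{lem}

\begin{proof}
List the components of $R\cap[r,s]$ and $S\cap[r,s]$ from left to right. Divide the list into groups, each consisting of some components of $R$ followed by some components of $S$. Let $J$ be the convex hull of a group. The set $(S\cap J)-(R\cap J)$ lies in $[0,|J|]$ and misses $P$. By the one-dimensional Brunn--Minkowski inequality, $|R\cap J|+|S\cap J|\le(1-\theta)|J|$. Sum over the groups.
\end{proof}

\subsection{Dimension or codimension one}
We prove (a). By reflection we may assume $k=1$; write $S=S_1$. Since $f/n+e\le1$, there is a least $j\in[1,n]$ with $je+f\le j$. We must show that $je+f\le n-t$.

By minimality we can take $\lambda$ with $j-1<\lambda<f+(j-1)e$. The step function $X=\sum_{l}1_{R_l}+(j-1)1_S$ has mean greater than $\lambda$. So a minimizer $r$ of $\int_0^rX-\lambda r$ satisfies $r<L$, and $\int_r^sX\ge\lambda(s-r)$ for all $s\in[r,L]$. As $X=j-1$ on $S$, the set $R_j$ contains $r$ and an interval to its right.

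Choose $s\in(r,L]$ to maximize the proportion $e'$ of $S$ in $[r,s]$, and put $L'=s-r$. Then $e'\ge e$, and $S$ is $(e',L')$-dense towards $s$. For $l\le j$ apply Lemma \ref{lem-Bes} on $[0,L']$, with $R_l-r$, $s-(S\cap[r,s])$ and $L'-P_{1l}$ in the roles of $R$, $P$ and $S$. This gives
$$|R_l\cap[r,s]|+|P_{1l}\cap[0,L']|\le(1-e')L'.$$
For $l>j$ the left side is at most $L'$, because $s-P_{1l}$ misses $R_l$. Summing over $l$, we get $\lambda-(j-1)e'+t\le n-je'$. Hence $\lambda+e\le n-t$. Let $\lambda\to f+(j-1)e$. \qed

\subsection{General $k$: short windows}
For (b), write $R=R_n$, $S=S_k$, $P=\bigcup P_{ij}$, and
$$\Gamma=[0,L]\setminus(R\cup S),\qquad D(I)=\sum_{i,j}|I\setminus(R_j\cup S_i)|\ge|\Gamma\cap I| .$$
Then $(R+P)\cap S=\emptyset$, and $P$ is $(\frac t{kn},L)$-dense from $0$. By \eqref{loaded}, $D([0,L])\le(kn-ne-kf)L$. So our goal is $D([0,L])\ge tL$.

We use two elementary inequalities. If $p\in P$ and $J,J+p\subset[0,L]$, then
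\begin{equation}\label{shift}
|R\cap(J+p)|\ge|R\cap J|-|\Gamma\cap(J+p)|,\qquad|S\cap J|\ge|S\cap(J+p)|-|\Gamma\cap J| .
\end{equation}
If $q\in P_{ij}$ and $y_1\le y_2$, then $(R_j\cap[y_1,y_2])+q$ misses $S_i$, and so
\begin{equation}\label{drift}
|[y_1,y_2+q]\setminus(R_j\cup S_i)|\ge|[y_1,y_1+q]\setminus S_i|-|R_j\cap[y_2,y_2+q]| .
\end{equation}
The same holds for $R$, $S$ and $q\in P$.

\begin{lem}\label{lem-short}
Let $w\le L\le Cw$, and let $t$ be small in terms of $C$. If $R$ is $(0.9,w)$-dense from $0$ and $S$ is $(0.9,w)$-dense towards $L$, then $D([0,L])\ge tL$.
\end{lem}

\begin{proof}
We may assume $|\Gamma|\le tL\le\delta w$, where $\delta=Ct$. If $q\in P\cap[0,w]$, then \eqref{drift} with $y_1=0$, $y_2=L-q$ gives $|\Gamma|\ge0.8q$, so $q\le2\delta w$. Let $p=\min(P\cap[w,L])$, or $p=L$ if this set is empty. Then $P$ misses $(2\delta w,p)$, and therefore
\begin{equation}\label{tp}
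\sum_{i,j}|P_{ij}\cap[0,2\delta w]|\ge tp .
\end{equation}

Call an interval $I$ of length at least $w/2$ a \emph{transition} if $R$ fills a proportion $\ge0.89$ of its initial segment of length $w/4$, and $S$ does the same for its final segment. We claim that $D(I)\ge tp$.

Fix $i,j$, let $q=\max(P_{ij}\cap[0,2\delta w])$, and suppose $q>0$. By averaging, the two segments contain intervals $J_1=[y_1-q,y_1+q]$ and $J_2=[y_2,y_2+2q]$ with $|J_1\setminus R|,|J_2\setminus S|\le0.24q$. So the right side of \eqref{drift} is at least $0.52q$. If $|P_{ij}\cap[0,q]|>0.24q$, then $[y_2,y_2+q]$ contains no point $r$ of $R_j$, since $r+(P_{ij}\cap[0,q])$ would lie in $J_2\setminus S$. Likewise $[y_1,y_1+q]$ misses $S_i$, and the right side of \eqref{drift} equals $q$. In both cases $|I\setminus(R_j\cup S_i)|\ge|P_{ij}\cap[0,q]|$. The claim follows from \eqref{tp}.

Write $L=(m-1)p+L'$ with $m\in\mathbb N$ and $0<L'\le p$. If $m\ge2$, then $p\in P$. Iterating \eqref{shift} along non-overlapping translates loses at most $|\Gamma|\le\delta w$ in total. If $L'\ge w/2$, it follows that the $m$ intervals $[lp,lp+L']$ are non-overlapping transitions. Hence $D([0,L])\ge mtp\ge tL$.

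If $L'<w/2$, then $m\ge2$. The set $R$ fills at least $0.9$ of $[0,L']$ and at most $0.1$ of $[L-L',L]$. By \eqref{shift}, the intervals $[lp,lp+L']$ together contain measure at least $0.8L'$ of $\Gamma$. Thus $L'\le2\delta w$, and the $m-1$ intervals $[lp+L',(l+1)p]$ between them are transitions. Hence $D([0,L])\ge(m-1)tp+0.8L'\ge tL$.
\end{proof}

\subsection{General $k$: the induction}
Implicit constants now depend only on $\eta$ and $d$, and $t$ is small in terms of them. Put $\eta'=\min\{\frac1{100},\frac\eta{2d}\}$ and $F(J)=|R\cap J|+\frac12|\Gamma\cap J|$. Call a window \emph{balanced} if $F(J)\ge\eta'|J|$ for its initial segments and $F(J)\le(1-\eta')|J|$ for its final segments. The first condition holds if $S$ fills at most $1-2\eta'$ of every initial segment. The second holds if $R$ fills at most $1-2\eta'$ of every final segment. By \eqref{loaded}, $[0,L]$ is balanced.

We prove that $D(I)\ge t|I|$ for every balanced window, by induction on $\lfloor|I|/\dist(R,S)\rfloor$. If $I$ misses $R$ or $S$, then $|\Gamma\cap I|\ge2\eta'|I|$ and we are done.

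For the inductive step, cut $I$ at the vertices of the convex minorant of $x\mapsto F(I\cap(-\infty,x])$. The pieces are balanced, and it suffices to treat one of them. Rename it $[0,L]$ and restrict the system to it. Then $F([0,x])\ge\frac xLF([0,L])$ for all $x$, and so $F([p,L])\le F([0,L-p])$. Suppose, for a contradiction, that $D([0,L])<tL$. For $p\in P\cap[0,L]$ we get
\begin{equation}\label{shifted}
|[p,L]\setminus((R+p)\cup S)|\le F([p,L])-F([0,L-p])+|\Gamma|<tL .
\end{equation}

\medskip\noindent\emph{Step 1: the scale of $P$.}
Let $\Lambda=100/\eta'$. Let $\ell$ be the largest length of an interval $J\subset[0,L/8]$ with $|P\cap J|\ge\Lambda t|J|$. It is positive, since $P$ contains an interval starting at $0$. By \eqref{sun}, $P$ is $(\Lambda t/2,\ell)$-dense from some $p_1\le L/8$.

Put $P^*=P+[0,4\ell]$. If $2\ell y\le L/8$, each of the intervals $[2\ell b,2\ell(b+1)]$, $0\le b<y$, contains measure at most $2\Lambda t\ell$ of $P$. So at least $y/(kn\Lambda)$ of them meet $P$. As $0\in P$, it follows that
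\begin{equation}\label{Pstar}
|P^*\cap[0,x]|\gtrsim x,\qquad0\le x\le L .
\end{equation}
Schnirelmann's theorem \cite[Chapter I]{HR83} states that if $0\in Q\subset\Z_{\ge0}$ and $\#(Q\cap[1,y])\ge cy$ for all integers $y\le Y$, then every integer in $[0,Y]$ is a sum of $O_c(1)$ elements of $Q$. Apply it to $Q=\{b:b\ell\in P^*\}$, and recall that $[0,\ell]\subset P^*$. We obtain $h=O(1)$ such that every $x\in[0,L]$ is a sum of $h$ elements of $P^*$.

\medskip\noindent\emph{Step 2: one dense interval.}
Tile $[p_1,\infty)$ by cells of length $\ell/4$. Since $|R\cap[0,L/4]|\ge\eta'L/8$, at least $\eta'L/(2\ell)$ cells meet $(R\cap[0,L/4])+p_1$. For each of them consider the cell two places to the right, which lies in $[0,L/2]$.

Suppose this later cell meets $S$. Apply Lemma \ref{lem-Bes} to $R+p_1$, $S$ and $(P-p_1)\cap[0,\infty)$. It shows that the three consecutive cells contain measure at least $\Lambda t\ell/8$ of the set in \eqref{shifted}, with $p=p_1$. So this happens at most $24L/(\Lambda\ell)\le\eta'L/(4\ell)$ times. Moreover, $\Gamma$ fills more than $10^{-3}$ of at most $4000\,tL/\ell$ cells. Hence $R$ fills at least $0.999$ of some cell in $[0,L/2]$.

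Put $w=\ell/5$. By \eqref{sun}, $R$ is $(0.98,w)$-dense from some point of $[0,L/2-w]$. Let $r_1$ be the first such point. By reflection, the last point $s_1$ towards which $S$ is $(0.98,w)$-dense satisfies $s_1\ge L/2+w$.

\medskip\noindent\emph{Step 3: decomposition.}
Let $\mathcal R$ be the set of points of $[r_1,s_1]$ from which $R$ is $(0.9,w/2)$-dense, and $\mathcal S$ the set of those towards which $S$ is $(0.9,w/2)$-dense. These are disjoint compact sets, with $r_1\in\mathcal R$ and $s_1\in\mathcal S$. Cut $[r_1,s_1]$ into finitely many \emph{blocks} separated by \emph{gaps}. A block starts in $\mathcal R$ and ends in $\mathcal S$, and its points of $\mathcal R$ precede its points of $\mathcal S$. A gap has no interior point in $\mathcal R\cup\mathcal S$. Every block is longer than $w/2$, because $0.9+0.9>1$.

Suppose that $R$ is $(\theta,w')$-dense from $r$ but from no point of $[y,r)$. Then the first minimizer of $x\mapsto|R\cap[y,x]|-\theta x$ on $[y,r+w']$ is $r$. So $R$ fills at most $\theta$ of every final segment of $[y,r]$. This observation and its mirror image show that $[0,r_1]$, $[s_1,L]$ and all gaps are balanced. They are shorter than $L$ by at least $\dist(R,S)$, so each satisfies $D(I)\ge t|I|$ by induction.

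\medskip\noindent\emph{Step 4: long blocks are rare.}
Let $X$ be the union of all intervals $J\subset[r_1,s_1]$ of length $w$ with $|\Gamma\cap J|>\frac w{100(h+2)}$. Then $|\Gamma\cap X|\gtrsim|X|$. The $4(h+2)\ell$-neighbourhood $X^*$ of $X$ satisfies $|X^*|\lesssim|X|$. Let $\mathcal A_l$ be the set of $y\in[r_1,s_1-w]$ for which some $y'\ge r_1$ in $[y-4l\ell,y]$ satisfies
$$|R\cap[y',y'+w]|\ge\Big(0.98-\frac l{100(h+2)}\Big)w .$$
Then $r_1\in\mathcal A_0$. By \eqref{shift}, for $l\le h+1$,
\begin{equation}\label{propagate}
y\in\mathcal A_l,\quad p\in P^*,\quad y+p\in[r_1,s_1-w]\setminus X^*\quad\Longrightarrow\quad y+p\in\mathcal A_{l+1}.
\end{equation}

Suppose that $r_1+Z\in[r_1,s_1-w]$ lies outside $\mathcal A_{h+2}\cup X^*$. Put $B=P^*\cap[0,Z/2]$. By \eqref{propagate}, the set $Y_1=(r_1+B)\setminus X^*$ lies in $\mathcal A_1$, and $Y_2=r_1+Z-B$ misses $\mathcal A_{h+1}$. Write $x\in[0,Z]$ as a sum of $h$ elements of $P^*$. If $y\in Y_1$ and $y+x\in Y_2$, then adding one of the $h$ partial sums to $y$ gives a point of $X^*$. So $|Y_1\cap(Y_2-x)|\le h|X^*|$. Integrating in $x$ gives $|Y_1||Y_2|\le hZ|X^*|$. By \eqref{Pstar}, this forces $Z\lesssim|X|$.

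Thus $\mathcal A_{h+2}$ contains all of $[r_1,s_1-w]$ except for measure $O(|X|)$. By \eqref{sun}, its points are within $C_1w$ of $\mathcal R$, where $1\le C_1=O(1)$. The mirror statement holds for $\mathcal S$. Call a block \emph{long} if its length exceeds $100C_1w$. Such a block contains an open interval of half its length that misses $\mathcal R$ or misses $\mathcal S$. So the long blocks have total length $O(|X|)$. The same is true of gaps of that length.

Let $U$ be the union of the long blocks, the long gaps, and the blocks and gaps that meet $X$. Every component of $X$ has length at least $w$, so $|U|\lesssim|X|\lesssim D(U)$. Hence $D(U)\ge t|U|$. The remaining blocks satisfy $D(I)\ge t|I|$ by Lemma \ref{lem-short}, applied with $w/2$. Together with Step 3 this gives $D([0,L])\ge tL$, a contradiction. Proposition \ref{prop-comb} is proved. \qed

\section{Information at a pair of scales}\label{sec-info}

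Let $\nu$ be $t$-admissible and supported on matrices of norm at most $1$. Let $\mu$ be a probability measure on $[0,1)^d$. Take independent random variables $x=(y,z)\sim\mu$, $M\sim\nu$, and $\omega$ uniform in $[0,1)^k$, and put $Y=y+Mz+\omega$.

Fix an integer $q\ge2$, and let $\e=1/q$ and $K=40d$. For a large integer $N$ set
$$m=q\Big\lfloor\frac{\log_2N}{4Kq}\Big\rfloor,\qquad\rho=2^{-m}.$$
Thus $\rho$ is comparable to $N^{-1/(4K)}$. We write $[v]_r$ for the dyadic cube of side $\rho^r$ containing $v$, and sometimes identify a cube with its corner. An event is \emph{negligible} if its probability is $O(N^{-c})$, where the constants may depend on $q,\mu,\nu$ but not on the scales involved. We write $U\preceq V$ if $U\le V+C\e$ outside a negligible event, with $C=C(d)$.

For discrete random variables $A,B$, let $\iota(A|B)=\log_\rho\P(A\,|\,B,M,\omega)\ge0$, evaluated at the actual outcome. The chain rule holds pointwise. If $Q(\cdot|b)$ are sub-probability vectors, possibly depending on $(M,\omega)$, then $Q(A|B)/\P(A|B,M,\omega)$ has mean at most $1$. Hence
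\begin{equation}\label{coding}
\P\big(\iota(A|B)>\log_\rho Q(A|B)+\lambda\big)\le\rho^\lambda .
\end{equation}
In particular $\iota(A|B,B')\preceq\iota(A|B)$. Also $\iota(A|B)\preceq\lambda$ if $A$ takes $O(\rho^{-\lambda})$ values given $(B,M,\omega)$. In both statements the error can be taken to be $O(\e^2)$, so we may add up $q$ of them. Define
\begin{gather*}
g(r,s)=\iota([z]_r,[Y]_s),\qquad\tau(p)=\log_\rho\big(\nu([M]_{p+1})/\nu([M]_p)\big),\\
\beta(r,s)=g(r+1,s)-g(r,s),\qquad\alpha(r,s)=g(r,s+1)-g(r,s).
\end{gather*}
Then $\beta(r,s')\preceq\beta(r,s)$ for $s'\ge s$, and $\alpha(r',s)\preceq\alpha(r,s)$ for $r'\ge r$.

\subsection{A slope at each scale}
This subsection is the only place where \eqref{schubert} is used. Fix $r$, and let $\xi_l=[x]_{r+l/q}$ for $0\le l\le q$. Fix a $\rho^\e$-net, of size $\rho^{-O(\e)}$, in the set of all subspaces of $\R^d$. For a subspace $W$, let $W^\natural$ be a nearest net point of the same dimension, and put
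$$X_l(W)=[\pi_{(W^\natural)^\perp}\xi_l]_{r+l/q},\qquad h_r(W)=\sum_{l=1}^q\iota(X_l(W)\,|\,\xi_{l-1}).$$
The function $h_r$ depends only on $x$. When $W$ is random, $h_r(W)$ denotes its value at $W$. Note that inside $\xi_{l-1}$, replacing $W$ by $W^\natural$ changes distances by only $O(\rho^{r+l/q})$.

\begin{lem}\label{lem-slope}
There is $\sigma_r=\sigma_r(x)\in[0,1]$ such that outside a negligible event, for all subspaces $W\subset\ker\pi_M\subset W'$,
$$h_r(0)-h_r(W)\le\sigma_r\dim W+C\e,\qquad h_r(W')\ge\sigma_r\codim W'-C\e .$$
\end{lem}

\begin{proof}
Write $h=h_r$. Call $(W_0,W,W',W_1)$ \emph{good} if $W+W'\subset W_1$ and
$$\dist(v,W_0)\le\rho^{-2\e^2}(\dist(v,W)+\dist(v,W'))\quad\text{for all }v .$$
We claim that outside a negligible event, all good quadruples satisfy
\begin{equation}\label{submod}
h(W_0)+h(W_1)\le h(W)+h(W')+C\e .
\end{equation}
Fix a good quadruple and condition on $\xi_{l-1}$. Let $A_0,A,A',A_1$ be the four variables $X_l(\cdot)$. The pair $(A,A')$ determines $A_0$ up to $\rho^{-O(\e^2)}$ values, and each of $A,A'$ determines $A_1$ up to $O(1)$ values. Pointwise,
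\begin{multline*}
\iota(A_0)+\iota(A_1)-\iota(A)-\iota(A')\le\iota(A_0|A,A',A_1)+\iota(A_1|A)+\iota(A_1|A')\\
+\big(\iota(A'|A,A_1)-\iota(A'|A_1)\big).
\end{multline*}
Each of the four terms $\Theta_l$ on the right is a function of $\xi_l$, and $\E[\rho^{-\Theta_l}|\xi_{l-1}]\le\rho^{-O(\e^2)}$ as in \eqref{coding}. Multiplying over $l$ gives $\P(\sum_l\Theta_l>\lambda)\le\rho^{\lambda-O(\e)}$. Taking $\lambda=C\e$ with $C$ large, we can afford a union bound over all quadruples of net points. This proves \eqref{submod}. The same argument, applied to $\iota(\xi_l|X_l(W),\xi_{l-1})$, gives $h(0)-h(W)\le\dim W+C\e$ for all $W$.

Let $-\sigma$ be a subgradient at $k$ of the convex minorant of $b\mapsto\min_{\dim W=b}h(W)$. Then $h(W)+\sigma\dim W$ has minimizers $W_-$ and $W_+$ with $\dim W_-\le k\le\dim W_+$. Choose $k$-planes $U_-\supset W_-$ and $U_+\subset W_+$. They depend only on $x$. So by \eqref{schubert}, outside a negligible event, $\pi_M$ has least singular value at least $\rho^{\e^2}$ on both.

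Then for $W\subset\ker\pi_M\subset W'$ the quadruples
$$(0,\,W,\,W_-,\,W+W_-)\quad\text{and}\quad(W'\cap W_+,\,W',\,W_+,\,\R^d)$$
are good. The first is good because $\pi_M$ kills $W$ and is bounded below on $W_-$. For the second, any $v\in W_+$ can be moved into $W'$ by a vector of $U_+$ of length $O(\rho^{-\e^2}\dist(v,W'))$. By \eqref{submod} and minimality,
\begin{gather*}
h(0)-h(W)\le h(W_-)-h(W+W_-)+C\e\le\sigma\dim W+C\e,\\
h(W')\ge h(W'\cap W_+)-h(W_+)-C\e\ge\sigma\codim W'-C\e .
\end{gather*}
Since $h\ge0$ and $h(0)-h(W)\le\dim W+C\e$, both bounds survive when $\sigma$ is replaced by the nearest point $\sigma_r$ of $[0,1]$.
\end{proof}

\begin{lem}\label{lem-bounds}
Let $T=([z]_r,[Y]_s)$. Let $A\subset\R^k$ and $B\subset\R^n$ be subspaces, and $z_T$ a point, all determined by $(T,M,\omega)$.
\begin{enumerate}[(a)]
\item If $s\ge r+1$ and $\dist(z,z_T+B)\lesssim\rho^{r+1}$ outside a negligible event, then $\beta(r,s)\preceq\sigma_r\dim B$.
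\item If $s\ge r$, then $\iota([\pi_{A^\perp}Y]_{s+1}|T)\succeq\sigma_s\codim A$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $W=\{(-Mb,b):b\in B\}\subset\ker\pi_M$. Outside a negligible event, $T$ confines $x$ to the $O(\rho^{r+1})$-neighbourhood of a translate of $W$. We have
$$\beta(r,s)\le\iota(\xi_q|T)=\iota(\xi_0|T)+\sum_{l=1}^q\iota(\xi_l|\xi_{l-1},T),$$
and $\iota(\xi_0|T)\preceq0$. Given $(\xi_{l-1},T)$, the cubes $\xi_l$ meeting that neighbourhood produce $O(1)$ values of $X_l(W)$. For these cubes let $Q$ be a small constant times $\mu(\xi_l\,|\,\xi_{l-1},X_l(W))$, computed with $W$ held fixed, and let $Q=0$ for the others. This is a sub-probability vector. By \eqref{coding}, $\beta(r,s)\preceq h_r(0)-h_r(W)$. Apply Lemma \ref{lem-slope}.

(b) Now let $\xi_l$ and $X_l$ refer to the scale $s$. Put $W'=\pi_M^{-1}A$ and $Y_l=[\pi_{A^\perp}Y]_{s+l/q}$. The cube $\xi_{l-1}$ determines $(T,Y_{l-1})$ up to $O(1)$ values, and $(\xi_{l-1},T,Y_l)$ determines $X_l(W')$ up to $O(1)$ values. Hence
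$$\iota(Y_q|T)\succeq\sum_l\iota(Y_l|Y_{l-1},T,\xi_{l-1})\succeq\sum_l\iota(X_l(W'),Y_l,T\,|\,\xi_{l-1})\ge h_s(W').$$
The last inequality is pointwise, because $T$ determines $W'$. Apply Lemma \ref{lem-slope}.
\end{proof}

\subsection{The branching scales of $\nu$}
Consider the covariance of $\rho^{-p}M$ given $[M]_p$. Let $\Pi_p$ be the orthogonal projection of $\R^{k\times n}$ onto the span of its eigenvectors with eigenvalue at least $\rho^4$. By Chebyshev's inequality, with probability $1-O(\rho^2)$ the matrix $M$ is within $\rho^{p+1}$ of a translate of that span determined by $[M]_p$. Counting cubes as in \eqref{coding}, we get $\tau(p)\preceq\operatorname{rank}\Pi_p$.

Declare $p\in\mathcal P_{ij}$ if every $i$-dimensional $U\subset\R^k$ and every $j$-dimensional $B\subset\R^n$ contain unit vectors $\xi\in U$, $b\in B$ with $|\Pi_p(\xi\otimes b)|^2\ge\frac1{kn}$. We claim that
\begin{equation}\label{young}
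\tau(p)\preceq\operatorname{rank}\Pi_p\le\#\{(i,j):p\in\mathcal P_{ij}\}.
\end{equation}
Indeed, the pairs with $p\notin\mathcal P_{ij}$ form a Young diagram; let $\kappa_0\le kn$ be its size. For each nonempty column $j$, take subspaces $U_j,B_j$ that witness its top box. Since $\dim B_j=j$, we can choose orthonormal vectors $b_j\in B_j$ one after another. Tensoring $b_j$ with an orthonormal basis of $U_j$ produces $\kappa_0$ orthonormal matrices $v$ with $|\Pi_pv|^2<\frac1{kn}$. So $\operatorname{trace}(1-\Pi_p)>\kappa_0-1$, which proves the claim.

\subsection{The relation between scales}
Fix integers $0\le r_0<s_0\le N$ and a large constant $C_0=C_0(d)$. For $r_0\le r,s<s_0$ define
\begin{align*}
w_j(r)&=\min\big\{\sigma_r,\ (\beta(r,s_0)-(j-1)\sigma_r-C_0\e)_+\big\},\\
v_i(s)&=\min\big\{1-\sigma_s,\ (k-\alpha(r_0,s)-(i-1)(1-\sigma_s)-C_0\e)_+\big\}.
\end{align*}
These are non-increasing in $j$ and $i$, and $w_1(r)+v_1(r)\le1$. Lemma \ref{lem-bounds} with $B=\R^n$ and $A=0$ gives
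\begin{equation}\label{weights}
\sum_jw_j(r)\succeq\beta(r,s_0),\qquad\sum_iv_i(s)\succeq k-\alpha(r_0,s).
\end{equation}

\begin{prop}\label{prop-key}
There is $c>0$ such that outside a negligible event, for each $i,j$, at most $N^{2-c}$ triples $(r,p,s)$ satisfy
\begin{equation}\label{triple}
w_j(r)>0,\qquad p\in\mathcal P_{ij},\qquad v_i(s)>0,\qquad r+p-s\in\{2,3\}.
\end{equation}
\end{prop}

\begin{proof}
Only $O(N)$ triples have $p<K+4$. Pick $(r,p,s)$ uniformly at random among all triples with $0\le r,s\le N$, $p\ge K+4$ and $r+p-s\in\{2,3\}$. By Markov's inequality it suffices to show that \eqref{triple} is then negligible.

Let $T=([z]_r,[Y]_{s-K})$, and let $\lambda_T$ be the law of $Y$ given $(T,M,\omega)$. For a signed measure $\lambda$ on $\R^k$, write $\lambda^v$ for its translate by $v$, and put $\|\lambda\|=\|\lambda*\chi\|_{L^1}$. Here $\chi$ is the uniform density on $[-\rho^{s+1},\rho^{s+1}]^k$. Moving mass by a distance $\delta$ changes this seminorm by $O(\delta\rho^{-s-1})$ per unit of mass.

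\medskip\noindent\emph{Step 1: independence.}
By the chain rule for Shannon's mutual information,
$$\sum_{0\le r',s'<N+K}I\big([z]_{r'+1};[Y]_{s'+1}\,\big|\,[z]_{r'},[Y]_{s'},M,\omega\big)\le H([z]_{N+K})\lesssim mN .$$
Put $\zeta=[z]_{r+K}$. The quantity $I(\zeta;[Y]_{s+K}|T,M,\omega)$ is a sum of $2K^2$ of these terms, so its average over $(r,p,s)$ is $O(m/N)=O(\rho^{2K})$. Given $(M,\omega)$, let $\lambda_{T,\zeta}$ be the law of $Y$ restricted to the event $\{T,\zeta\}$, and let $a_{T,\zeta}$ be its total mass. By Pinsker's inequality,
\begin{equation}\label{indep}
\E\sum_{T,\zeta}\|\lambda_{T,\zeta}-a_{T,\zeta}\lambda_T\|\lesssim\rho^{K-1}.
\end{equation}

\medskip\noindent\emph{Step 2: invariance.}
Sample $M'$ from $\nu$ conditioned on $[M]_p$, independently of everything else. Put $\Delta=M'-M$ and $Y'=Y+\Delta(z-[z]_r)$. Define $\lambda'_T,\lambda'_{T,\zeta},a'_{T,\zeta}$ as above with $Y'$ in place of $Y$, given $(M,M',\omega)$.

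On each fixed cube $[z]_r$ we have $Y'=y+M'z+\omega'$, where $(M',\omega'\bmod\Z^k)$ has the same law as $(M,\omega)$. So \eqref{indep} holds for the primed objects as well. Since $|Y'-Y|\lesssim\rho^{r+p}\le\rho^{s+2}$ and $\omega$ is uniform, $[Y']_{s-K}\ne[Y]_{s-K}$ has probability $O(\rho^K)$. Also $Y'=Y+\Delta(\zeta-[z]_r)+O(\rho^{s+K+2})$. Therefore
$$\E\sum_{T,\zeta}\Big(\big\|\lambda_{T,\zeta}^{\Delta(\zeta-[z]_r)}-\lambda'_{T,\zeta}\big\|+|a_{T,\zeta}-a'_{T,\zeta}|\Big)\lesssim\rho^K .$$
Combining the three estimates,
$$\E\sum_{T,\zeta}a_{T,\zeta}\big\|\lambda_T^{\Delta(\zeta-[z]_r)}-\lambda'_T\big\|\lesssim\rho^{K-1}.$$
The measure $\lambda'_T$ does not depend on $\zeta$. Let $z',z''$ be independent samples of $z$ given $(T,M,\omega)$, and put $v=\Delta(z'-z'')$. The triangle inequality gives $\E\|\lambda_T^v-\lambda_T\|\lesssim\rho^{K-1}$. So outside a negligible event,
\begin{equation}\label{inv}
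\E\big[\,\|\lambda_T^v-\lambda_T\|\ \big|\ r,p,s,T,M,\omega\big]\le\rho^{K/2}.
\end{equation}

\medskip\noindent\emph{Step 3: an invariant subspace.}
Consider the covariance of $\rho^{-r}z$ given $(T,M,\omega)$, and let $B$ be the span of its eigenvectors with eigenvalue at least $\rho^4$. By Chebyshev's inequality and Lemma \ref{lem-bounds}(a), $\beta(r,s_0)\preceq\beta(r,s-K)\preceq\sigma_r\dim B$. So outside a negligible event, $w_j(r)>0$ implies $\dim B\ge j$.

Condition on values of $(r,p,s,T,M,\omega)$ for which $\dim B\ge j$, $p\in\mathcal P_{ij}$, and \eqref{inv} holds. Put $\hat v=\rho^{-r-p}v$, so that $|\hat v|\lesssim1$. Since $\Delta$ and $z'-z''$ are now independent, for unit vectors $\xi\in\R^k$ and $b\in B$ we have
$$\E(\xi\cdot\hat v)^2\ge\rho^8|\Pi_p(\xi\otimes b)|^2 .$$
Let $A_0\subset\R^k$ have dimension at most $k-i$. By the definition of $\mathcal P_{ij}$, the right side is $\gtrsim\rho^8$ for some $\xi\perp A_0$ and some $b$. So $\dist(\hat v,A_0)\gtrsim\rho^4$ with probability $\gtrsim\rho^8$.

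By \eqref{inv}, we can therefore choose $k-i+1$ values of $v$ successively, each with $\|\lambda_T^v-\lambda_T\|\le\rho^{K/2-9}$ and at distance $\gtrsim\rho^{r+p+4}$ from the span of the previous ones. Let $A$ be their span. Every $v'\in A$ with $|v'|\le\rho^s$ is within $O(\rho^{s+2})$ of an integer combination of them, with coefficients $O(\rho^{-4k-3})$. Since $K/2\ge4k+13$, the triangle inequality gives
\begin{equation}\label{invA}
\|\lambda_T^{v'}-\lambda_T\|\lesssim\rho,\qquad v'\in A,\ |v'|\le\rho^s .
\end{equation}

\medskip\noindent\emph{Step 4: the projection is uniform along $A$.}
Let $T_1=([z]_r,[Y]_s)$ and $\bar Y=[\pi_{A^\perp}Y]_{s+1}$. Let $\mathcal H$ be the set of values of $Y$ for which $\iota([Y]_{s+1}|\bar Y,T_1)<\dim A-\e$. For each value of $([Y]_s,\bar Y)$, the corresponding part of $\mathcal H$ meets at most $\rho^{\e-\dim A}$ cubes of side $\rho^{s+1}$.

Hence, for any point $Y_0$, only a proportion $O(\rho^\e)$ of the $v'$ in \eqref{invA} satisfy $Y_0+v'\in\mathcal H+\supp\chi$. Averaging \eqref{invA} over $v'$,
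$$\lambda_T(\mathcal H)\le(\lambda_T*\chi)(\mathcal H+\supp\chi)\lesssim\rho^\e+\rho .$$
Now $\bar Y$ takes $O(1)$ values given $([Y]_{s+1},T_1)$. Apply Lemma \ref{lem-bounds}(b), setting $A=0$ when the conditions of Step 3 fail. On the event that they hold, we obtain
$$\alpha(r_0,s)\succeq\alpha(r,s)\succeq\iota(\bar Y|T_1)+\iota([Y]_{s+1}|\bar Y,T_1)\succeq(i-1)\sigma_s+k-i+1 .$$
If $C_0$ is large enough, this says that $v_i(s)=0$. So \eqref{triple} is negligible.
\end{proof}

\section{Proof of the projection theorems}\label{sec-proof}

Let $\dH E=a$ and $0<u<\min\{a,k\}$. Suppose that $\dH\pi_VE<u$ for all $V$ in a set of positive outer $\nu$-measure. It suffices to show that $u\ge\frac{ka+t}d$ in the setting of Theorem \ref{thm-main}, and that $u\ge\Phi(a,t)$ in the setting of Theorem \ref{thm-all-t}. After rotating, restricting and normalizing, we may assume that $\nu$ lives on matrices of norm at most $1$.

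\subsection{Passing to the limit}

\begin{prop}\label{prop-limit}
There is a Lipschitz function $\g$ on $\{0\le r\le s\le1\}$, non-decreasing in each variable, with $\g(0,0)=0$, $\g(0,1)\le u$, $\g(r,r)\ge ar$, and
\begin{equation}\label{gsub}
\g(r,s)+\g(r',s')\le\g(r,s')+\g(r',s),\qquad r\le r'\le s\le s'.
\end{equation}
If $\dP E=a$, we can arrange that $\g(r,r)=ar$. For all rationals $0\le r_0<s_0\le1$ there are measurable $[0,1]$-valued functions $\phi_j,\psi_i$ on $[r_0,s_0]$ and $\theta_{ij}$ on $[0,1]$ such that, almost everywhere:
\begin{enumerate}
\item[(P1)] $\phi_1\ge\dots\ge\phi_n$, $\ \psi_1\ge\dots\ge\psi_k$, and $\phi_1+\psi_1\le1$;
\item[(P2)] $\sum_j\phi_j(r)\ge\partial_r\g(r,s_0)$ and $\sum_i\psi_i(s)\ge k-\partial_s\g(r_0,s)$;
\item[(P3)] $\int_0^x\sum_{i,j}\theta_{ij}\ge tx$;
\item[(P4)] if $\phi_j(r)>0$ and $\psi_i(r+p)>0$, then $\theta_{ij}(p)\le(1-\phi_j(r)-\psi_i(r+p))_+$.
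\end{enumerate}
\end{prop}

\begin{proof}
Fix a large $q$, and let $\e=1/q$. By Frostman's lemma, a compact subset of $E$ supports a probability measure $\mu$ with $\mu(B(x,\delta))\lesssim\delta^{a-\e}$. If $\dP E=a$, we can also arrange that $\supp\mu$ has upper box dimension at most $a+\e$. A homothety moves $\mu$ into $[0,1)^d$.

By Fubini's theorem, with positive probability $\pi_M\mu$ has lower local dimension less than $u$ at $\pi_Mx$. Let $N$ run through the numbers $\lfloor(1+\e)^l\rfloor$. On that event, $\pi_M\mu(B(\pi_Mx,\rho^N))\ge\rho^{(1+2\e)uN}$ for infinitely many such $N$. Negligible probabilities are summable along this sequence. By the Borel--Cantelli lemma, we can fix an outcome and an arbitrarily large $N$ for which this lower bound holds and all the statements below are true. Here \emph{grid points} are the integers $\lfloor bN/q!\rfloor$, $0\le b\le q!$, and $o(\cdot)$ refers to $N\to\infty$.
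\begin{itemize}
\item $g(0,N)\le(1+2\e)uN+1$. Use \eqref{coding}, with $Q$ a small multiple of the mass of the tripled cube.
\item All values of $\alpha,\beta,\tau$ at scales up to $N$, and $g(0,0)$, are $O_d(1)$. Use \eqref{coding} with $\lambda=12K$ and a union bound.
\item $g(r,r)\ge(a-\e)r-o(N)$ and $\sum_{p<x}\tau(p)\ge tx-o(N)$, by the Frostman conditions.
\item At grid points, $g$ satisfies \eqref{gsub} up to $O(1)$. If $\dP E=a$, then also $g(r,r)\le(a+\e)r+o(N)$ there. Both follow from \eqref{coding}.
\item For all grid points $r_0<s_0$, the conclusion of Proposition \ref{prop-key} holds, and \eqref{young} and \eqref{weights} hold with error $O(\e)$ at all but $o(N)$ scales.
\end{itemize}
Now let $q\to\infty$, with $N=N(q)$ growing fast enough. Along a subsequence, $N^{-1}g(\lfloor rN\rfloor,\lfloor sN\rfloor)$ converges uniformly to some $\g$. For every rational window, the functions $w_j,v_i,1_{\mathcal P_{ij}}$, rescaled by $N$, converge weakly to some $\phi_j,\psi_i,\theta_{ij}$. This gives everything except (P4).

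Green's removal lemma \cite[Theorem 1.5]{Gre05} states the following. If three subsets of an abelian group of order $N'$ have $o(N'^2)$ solutions to $a_1+a_2+a_3=0$, then deleting $o(N')$ elements destroys all solutions. Apply it twice in $\Z/10N\Z$. After deleting $o(N)$ elements from $\{w_j>0\}$, $\mathcal P_{ij}$ and $\{v_i>0\}$, no triple satisfies \eqref{triple}. Taking unions over the remaining elements, put
$$R=\tfrac1N\bigcup[r,r+1),\qquad P=\tfrac1N\bigcup[p,p+1),\qquad S=\tfrac1N\bigcup[s+3,s+4).$$
Then $(R+P)\cap S=\emptyset$. Along a further subsequence, the three indicator functions converge weakly to $\phi\ge\phi_j$, $\theta_{ij}$ and $\psi\ge\psi_i$.

Let $r,p,r+p$ be interior Lebesgue points of $\phi,\theta_{ij},\psi$, at which all three values are positive. Take $\delta$ small, then $h$ small, then $q$ large. Then the distribution functions of $R$, $P$, $S$ on $[r,r+h]$, $[p,p+h]$, $[r+p,r+p+h]$ are linear up to $\delta^2h$. Minimizing as in \eqref{sun}, we find $p'\in P\cap[p,p+\delta h]$ from which $P$ is $(\theta_{ij}(p)-\delta,(1-\delta)h)$-dense. The set $R+p'$ has a point in $[r+p,r+p+2\delta h]$, and $S$ has a point in $[r+p+(1-2\delta)h,\,r+p+(1-\delta)h]$. Lemma \ref{lem-Bes}, applied between these two points, gives
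$$\phi(r)+\psi(r+p)\le1-\theta_{ij}(p)+O(\delta).$$
Letting $\delta\to0$ proves (P4).
\end{proof}

\subsection{Equal Hausdorff and packing dimension}
We prove Theorem \ref{thm-all-t}(ii). Here $\g(r,r)=ar$. Let $u_*\le u$ be the infimum of $\frac{\g(r,s)-ar}{s-r}$ over rational $r<s$. Given $\delta>0$, choose a window $[r_0,s_0]$ where this quotient is at most $u_*+\delta$. By \eqref{gsub}, for rational $r_0\le r<s\le s_0$,
\begin{gather*}
\g(r_0,s)-\g(r_0,r)\ge\g(r,s)-\g(r,r)\ge u_*(s-r),\\
\g(s,s_0)-\g(r,s_0)\le\g(s,s)-\g(r,s)\le(a-u_*)(s-r).
\end{gather*}
So $\partial_s\g(r_0,\cdot)-u_*$ and $a-u_*-\partial_r\g(\cdot,s_0)$ are non-negative, with means at most $\delta$. By (P2), there is a set $Z$ of positive measure on which $\sum\phi_j\ge a-u-2\delta$ and $\sum\psi_i\ge k-u-2\delta$.

Shrinking $Z$, we may assume that each $\phi_j$ and $\psi_i$ varies by at most $\delta$ on it, and that they are positive on $Z$ exactly for $j\le J$ and $i\le I$. For small $\delta$ we have $I,J\ge1$. By (P1),
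$$J(k-u)+I(a-u)\le IJ+O(\delta).$$
For all small $p$, the set $Z\cap(Z-p)$ has positive measure. Fix $z\in Z$. By (P1) and (P4), $\theta_{ij}(p)\le1-\phi_j(z)-\psi_i(z)+O(\delta)$ for $i\le I$, $j\le J$ and a.e.\ small $p$. Summing over all $i,j$ and using (P3),
$$t\le kn-J(k-u)-I(a-u)+O(\delta).$$
Letting $\delta\to0$ gives \eqref{region}. \qed

\subsection{Arbitrary Borel sets}
We first turn the functions back into sets.

\begin{lem}\label{lem-realize}
Suppose that (P1), (P3) and (P4) hold on a window. For every $\delta>0$ there is a $t$-system on that window with $|R_j\cap I|\ge\int_I\phi_j-\delta$ and $|S_i\cap I|\ge\int_I\psi_i-\delta$ for all subintervals $I$.
\end{lem}

\begin{proof}
Fix a small $\xi>0$, and rescale the window to $[0,H]$ with $H$ a large integer. Call $r\in\{1,\dots,H-2\}$ \emph{good} if there are constants $\bar\phi_j,\bar\psi_i\in[0,1]$ satisfying (P1) that are within $\xi$ of $\phi_j,\psi_i$ on all of $[r-1,r+2]$ except for measure $\frac13$. By Lusin's theorem, all but $\xi H$ integers in $[0,H)$ are good when $H$ is large. Put $\phi_j^*(r)=(\bar\phi_j-2\xi)_+$ and $\psi_i^*(r)=(\bar\psi_i-2\xi)_+$ for good $r$, and $0$ otherwise. Let $\theta^*_{ij}(p)$ be the mean of $\theta_{ij}$ on $[p,p+1]$.

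Suppose $\phi_j^*(r)>0$, $\psi_i^*(s)>0$ and $s-r-p\in\{0,1\}$. For every $p'\in[p,p+1]$, a positive measure set of $r'\in[r,r+1]$ satisfies $\phi_j(r')\ge\phi_j^*(r)+\xi$ and $\psi_i(r'+p')\ge\psi^*_i(s)+\xi$. So by (P4),
\begin{equation}\label{cells}
\theta_{ij}^*(p)\le(1-2\xi-\phi_j^*(r)-\psi_i^*(s))_+ .
\end{equation}
Omitting intervals of length zero, define
\begin{gather*}
R_j=\bigcup_r[r,r+\phi_j^*(r)],\qquad P_{ij}=\{0\}\cup\bigcup_p[p,p+\theta_{ij}^*(p)],\\
S_i=\bigcup_s[s+1-\xi-\psi_i^*(s),\,s+1-\xi].
\end{gather*}
By (P1), these families are nested and $R_1\cap S_1=\emptyset$. By \eqref{cells}, $(R_j+P_{ij})\cap S_i=\emptyset$. The function $x\mapsto\sum|P_{ij}\cap[0,x]|$ is at least $tx$ at integers by (P3), and it is concave between consecutive integers. So this is a $t$-system. The errors in the measures are $O(\xi H+1)$, which suffices after scaling back.
\end{proof}

Take $u'\in(u,\min\{a,k\})$, and consider
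$$\g(r,s)-(a-u')r-u's .$$
This function is non-negative on the diagonal and negative at $(0,1)$. So it attains its minimum at a point with $r<s$. Let $(r_0,s_0)$ be a nearby rational point, at which the value is within $\delta$ of the minimum. Compare it with the points $(r_0+x,s_0)$ and $(r_0,s_0-x)$. By (P2) and Lemma \ref{lem-realize}, we obtain a $t$-system on $[r_0,s_0]$ such that, for $0\le x\le s_0-r_0$,
$$\sum_j|R_j\cap[r_0,r_0+x]|\ge(a-u')x-O(\delta),\qquad\sum_i|S_i\cap[s_0-x,s_0]|\ge(k-u')x-O(\delta).$$

Fix $0<f<a-u'$ and $0<e<k-u'$. Move the left endpoint to a minimizer of $\sum_j|R_j\cap[r_0,r]|-fr$, and move the right endpoint in the mirror way. Each moves by $O(\delta)$, with constants depending on $e,f,u'$. So for small $\delta$ a nondegenerate window remains, and on it \eqref{loaded} holds. By letting $u'\to u$, we can take $e$ and $f$ as close as we like to $k-u$ and $a-u$.

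If $k=1$ or $n=1$, Proposition \ref{prop-comb}(a) now gives \eqref{region}. This proves Theorem \ref{thm-all-t}(i).

For Theorem \ref{thm-main}, let $\eta=\frac1{4d}\min\{a,d-a\}$ and $t_0=\min\{t_1(\eta,d),d\eta\}$. Suppose that $t\le t_0$ and $u<\frac{ka+t}d$. Then $a-u$ and $k-u$ both exceed $3\eta$, so Proposition \ref{prop-comb}(b) applies. It gives $n(k-u)+k(a-u)\le kn-t$, that is, $u\ge\frac{ka+t}d$. This contradiction completes the proof. \qed

\end{document}
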